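\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pe}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
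\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\pr}{pr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Pseudo-nullity in towers over CM-fields]
{Pseudo-nullity of unramified Iwasawa modules in towers over CM-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Greenberg's generalized conjecture predicts that the unramified Iwasawa module over the compositum of all $\Z_p$-extensions of a number field is pseudo-null.
Let $F_0$ be any totally real field, let $p \geq 5$ be a prime unramified in $F_0$, and let $H$ be the Hilbert $p$-class field of $F_0(\mu_p)$.
We prove the conjecture for every sufficiently large number field in the compositum of the $\Z_p$-extensions of $H$, and we show that the codimension of the Iwasawa module tends to infinity.
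Nothing is assumed about class numbers, Iwasawa invariants, or Leopoldt's conjecture.
The arithmetic input is a non-vanishing theorem for cup products modulo $p$, which we obtain from Heegner points on Shimura curves.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

For a number field $L$, let $\wt{L}$ be the compositum of its $\Z_p$-extensions, and let $X(\wt{L})$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $\wt{L}$.
Greenberg \cite[Conjecture 3.5]{Gre} conjectured that $X(\wt{L})$ is pseudo-null, that is, of codimension at least two over $\Z_p[[\Gal(\wt{L}/L)]]$.
This conjecture is the starting point of the higher codimension Iwasawa theory of Bleher, Chinburg, Greenberg, Kakde, Pappas, Sharifi, and Taylor \cite{BCG}, \cite{BCGb} and of Kataoka \cite{Kat}.
Where those papers describe an unramified Iwasawa module itself, they assume that it is pseudo-null.

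The cases of the conjecture proved in the literature require the arithmetic of the field to be small, or require a criterion to be checked.
Minardi \cite{Min} treated imaginary quadratic fields of class number prime to $p$.
Fujii \cite{Fuj} extended this to CM-fields in which $p$ splits completely, assuming also that the Iwasawa module of the real subfield vanishes.
McCallum \cite{McC} treated certain cyclotomic fields with $p$-class group of order $p$, and Sharifi \cite{Sha} verified the conjecture for $\Q(\mu_p)$ with $p < 1000$.
Further criteria are given in \cite{AB}, \cite{NQD}, and \cite{Yan}.

In this paper we start from an arbitrary totally real field and prove the conjecture unconditionally in all high layers of a canonical tower over it.
We state this result in \S \ref{subsec:first} and its arithmetic input in \S \ref{subsec:second}.
In \S \ref{subsec:idea} we describe the method.

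\subsection{The first main theorem}\label{subsec:first}

We fix a prime $p \geq 5$.

\begin{defn}
A CM-field $E$, with maximal real subfield $F$, is \emph{admissible} if $\mu_p \subset E$ and no $p$-adic prime of $F$ splits in $E$.
\end{defn}

If $F_0$ is any totally real field in which $p$ is unramified, then $F_0(\mu_p)$ is admissible.

\begin{thm}\label{thm:1}
Let $E$ be an admissible CM-field and $H$ its Hilbert $p$-class field.
For every $m$, there is a number field $L_m$ with $H \subset L_m \subset \wt{H}$ such that
\[
\codim X(\wt{L}) \geq m
\]
for every number field $L$ with $L_m \subset L \subset \wt{H}$.
In particular, Greenberg's generalized conjecture holds for all sufficiently large number fields in $\wt{H}/H$.

If $p$ does not divide the class number of $F$, the same is true with $E$ in place of $H$.
\end{thm}

Theorem \ref{thm:main} is a more precise statement.
It gives a lower bound for the codimension which is linear in the degree along an anticyclotomic $\Z_p$-extension, and it also applies to ray class fields.

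The theorem has two limitations.
It does not prove the conjecture for $E$ or $H$ themselves, and we give no bound for $L_m$.
Also, admissible fields are not $p$-ordinary, so they are not the CM-fields of \cite{BCGb} and \cite{Kat}.

\subsection{The second main theorem}\label{subsec:second}

Let $L \supset \mu_p$ be a number field.
We write $H^i(L, -)$ for the cohomology of the maximal extension of $L$ unramified outside $p$, and $H^i_c(L, -)$ for the compactly supported version.
Put $N(L) = H^1_c(L, \F_p)$.
There is an exact sequence
\begin{equation}\label{eq:N}
0 \to \F_p \to \bigoplus_{\pe \mid p} \F_p \to N(L) \to H^1(L, \F_p),
\end{equation}
and the image of the last map consists of the unramified characters that are trivial at all $p$-adic primes.
We call $c \in N(L)$ \emph{local} if it maps to zero in $H^1(L, \F_p)$.

Let $\Gamma$ be the Galois group of a multiple $\Z_p$-extension of $L$.
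Put $\Omega = \F_p[[\Gamma]]$, and let $\Psi$ be the tautological character with values in $\Omega^{\times}$.
After identifying $\mu_p$ with $\F_p$, each $c \in N(L)$ defines a pairing
\begin{gather*}
B_c: H^1(L, \Omega(\Psi)) \times H^1(L, \Omega(\Psi^{-1})) \to H^3_c(L, \Omega) = \Omega,\\
B_c(v, w) = c \cup v \cup w.
\end{gather*}

\begin{thm}\label{thm:2}
Let $E$ be an admissible CM-field and $\Gamma$ the Galois group of its maximal anticyclotomic multiple $\Z_p$-extension $E^{\ac}$.
\begin{itemize}
\item[(1)] The $\Omega$-module $H^2(E, \Omega(\Psi))$ is torsion.
\item[(2)] If $c \in N(E)$ is non-zero and local, then $B_c \neq 0$.
\item[(3)] If $c \in N(E)$ is non-zero and complex conjugation sends $c$ to $-c$, then $B_c \neq 0$.
\end{itemize}
\end{thm}

\subsection{The key idea of the proof}\label{subsec:idea}

\subsubsection{Review of earlier methods}

McCallum and Sharifi \cite{MS} and Sharifi \cite{Sha}, who credits part of the argument to Greenberg, deduced pseudo-nullity for $\Q(\mu_p)$ from the non-vanishing of cup products of units.
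Their non-vanishing statements rest on computation.
We use the same link, in the form of a tangent cone estimate like that of Green and Lazarsfeld \cite{GL}.

Our other tools come from the arithmetic of elliptic curves.
They are Kolyvagin's derivative classes \cite{Kol} and the method by which Cornut \cite{Cor} and Vatsal \cite{Vat} proved that Heegner points are non-trivial in towers.
Heegner points were first placed in Hida families by Howard \cite{How}.

\subsubsection{Idea of this paper}

Let $\eta$ be the quadratic character of $E/F$.
Since $E = F(\mu_p)$, it is also the mod $p$ cyclotomic character.
For a suitable anticyclotomic character $\chi$ of $p$-power order, the weight one form $\Ind \chi$ lies in several nearly ordinary families, one for each choice of $1$ or $\eta$ at each $p$-adic prime.
Each family realizes a reduction $V$ of $\Ind \chi$ as a quotient of the $p$-torsion of the Jacobian of a Shimura curve.

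Over $E$, both constituents of $V$ are trivial.
Heegner points with values in $V$ therefore control the cohomology of $\Omega(\Psi)$ itself.
Varying the family gives Theorem \ref{thm:2}(2), and choosing $\chi$ so that $V$ is the extension defined by $c$ gives (3).

This misses the classes that come from the class group of $F$.
They become local over the Hilbert class field of $F$, and then (2) applies to them.
This is why a Hilbert class field appears in Theorem \ref{thm:1}.

\subsection{Organization of this paper}

Section \ref{sec:alg} reduces bounds for the codimension to the non-vanishing of the pairings $B_c$.
Section \ref{sec:curves} constructs the quotients $V$, and \S \ref{sec:heegner} studies their Heegner classes.
Theorems \ref{thm:2} and \ref{thm:1} are proved in \S \ref{sec:second} and \S \ref{sec:first}.
Appendix \ref{sec:app} contains a variant of Ihara's lemma that is used in \S \ref{sec:heegner}.

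\subsection{A list of notations}

The codimension of a module is the height of its annihilator, and is $\infty$ for the zero module.
We write $G_L$ for the absolute Galois group of a field $L$, and $\sN v$ for the norm of a prime $v$.
For a number field $L$, let $L^{(p)}$ be its maximal pro-$p$ extension unramified outside $p$.
We put
\[
\Gamma_L = \Gal(\wt{L}/L), \qquad \Omega_L = \F_p[[\Gamma_L]], \qquad Y(L) = H^2(L, \Omega_L(\Psi_L)),
\]
where $\Psi_L$ is the tautological character.

We freely use Poitou--Tate duality, the Euler characteristic formulas, and the perfectness and base change properties of cohomology complexes \cite{Nek06}.
For $L \supset \mu_p$, the functor $H^2(L, -)$ is right exact, and $N(L)$ is dual to $H^2(L, \F_p)$.
Hence, for a finite Galois extension $L'/L$ unramified outside $p$, restriction gives
\begin{equation}\label{eq:descent}
N(L) \simeq N(L')^{\Gal(L'/L)}.
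\end{equation}

\section{The key algebraic propositions}\label{sec:alg}

All number fields in this section contain $\mu_p$.

\subsection{Cup products and codimension}

For $c \in N(L) \otimes \ol{\F}_p$, let $b_c$ be the bilinear form $(v, w) \mapsto c \cup v \cup w$ on $H^1(L, \ol{\F}_p)$.

\begin{prop}\label{prop:cone}
Put $h = \dim N(L)$.
If $b_c$ has rank at least $r$ for every non-zero $c \in N(L) \otimes \ol{\F}_p$, then $\codim Y(L) \geq r - 2h$.
\end{prop}

\begin{proof}
We may assume $h > 0$, since otherwise $Y(L) = 0$.
A minimal free model of the cohomology complex of $\Omega_L(\Psi_L)$ gives a presentation
\[
H^1(L, \F_p) \otimes \Omega_L \to H^2(L, \F_p) \otimes \Omega_L \to Y(L) \to 0
\]
with entries in the maximal ideal.
The tangent space of $\Omega_L$ is $\Hom(\Gamma_L, \F_p) \subset H^1(L, \F_p)$.
By base change to the dual numbers, the linear part of the presentation at a tangent vector $v$ is $w \mapsto \pm v \cup w$.

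The graded module of $Y(L)$ is a quotient of the cokernel of this linear part.
So $\dim Y(L) \leq \dim Z$, where $Z$ is the set of $v \in \Theta = \Hom(\Gamma_L, \ol{\F}_p)$ for which $v \cup (-)$ is not surjective.
By duality,
\[
Z = \bigcup_{c \neq 0} \{ v \in \Theta \mid b_c(v, -) = 0 \}.
\]
We have $\dim H^1(L, \F_p) = r_2(L) + 1 + h$ and $\dim \Theta \geq r_2(L) + 1$.
Thus each subspace in the union has codimension at least $r - h$ in $\Theta$.
These subspaces are parametrized by a projective space of dimension $h - 1$, and the assertion follows.
\end{proof}

\begin{prop}\label{prop:ascent}
Suppose that $\codim Y(L) \geq m$ and $\rank_{\Z_p} \Gamma_L \geq m$.
Then $\codim X(\wt{L'}) \geq m$ for every finite extension $L'$ of $L$ contained in $L^{(p)}$.
\end{prop}

\begin{proof}
By base change and Shapiro's lemma,
\[
Y(L') \otimes_{\Omega_{L'}} \Omega_L \simeq H^2(L, \Omega_L(\Psi_L) \otimes \F_p[G_L/G_{L'}]).
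\]
All composition factors of $\F_p[G_L/G_{L'}]$ are trivial, so this module is supported on the support of $Y(L)$.
Let $\Omega'$ be the image of $\Omega_{L'}$ in $\Omega_L$.
It is the Iwasawa algebra of an open subgroup of $\Gamma_L$, so $\Omega_L$ is finite and free over $\Omega'$.
Hence $Y(L') \otimes \Omega'$ has codimension at least $m$ over $\Omega'$.
The kernel of $\Omega_{L'} \to \Omega'$ is generated by $\dim \Omega_{L'} - \dim \Omega'$ elements.
Therefore $\codim Y(L') \geq m$.

Let $\mathcal{H}$ be the second Iwasawa cohomology group of $\Z_p(1)$ over $\wt{L'}$.
Up to the involution of the Iwasawa algebra, $\mathcal{H}/p \simeq Y(L')$.
So $\mathcal{H}$ has codimension at least $m$ over $\Z_p[[\Gamma_{L'}]]$.
Put $\mathcal{Z} = \bigoplus_{\pe \mid p} \Z_p[[\Gamma_{L'}/D_{\pe}]]$, where $D_{\pe}$ is the decomposition group.
If $X'$ is the totally split quotient of $X(\wt{L'})$, we have exact sequences
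\[
0 \to X' \to \mathcal{H} \to \mathcal{Z} \to \Z_p \to 0,
\qquad
\mathcal{Z} \to X(\wt{L'}) \to X' \to 0.
\]
The first shows that $X'$ and $\mathcal{Z}$ have codimension at least $m$, and the second finishes the proof.
\end{proof}

\subsection{A criterion in towers}

\begin{prop}\label{prop:criterion}
Let $\Gamma \simeq \Z_p^d$, with $d \geq 1$, be the Galois group of an extension of $L$.
Suppose that $H^2(L, \Omega(\Psi))$ is torsion and that $B_c \neq 0$ for every non-zero $c \in N(L)$.
Then this extension contains a $\Z_p$-extension $\bigcup_n L_n$ of $L$ such that, for some $\varepsilon > 0$, we have $\codim Y(L_n) \geq \varepsilon p^n$ for all large $n$.
\end{prop}

\begin{proof}
We first reduce to $d = 1$.
Let $f \in \Omega$ be the product of a non-zero annihilator of $H^2(L, \Omega(\Psi))$ and one non-zero value of $B_c$ for each of the finitely many $c \neq 0$.
Let $\gamma_1, \dots, \gamma_d$ be a basis of $\Gamma$.
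If $d \geq 2$, the elements $\gamma_d - \gamma_1^{p^a}$ are pairwise non-associate primes of $\Omega$, so one of them does not divide $f$.
The hypotheses then pass to the corresponding quotient of $\Gamma$, which is isomorphic to $\Z_p^{d-1}$.
By induction we may assume $\Omega = \F_p[[t]]$.

Now $H^2(L_n, \F_p) \simeq H^2(L, \Omega(\Psi))/t^{p^n}$ has bounded dimension.
By \eqref{eq:descent}, there is an $a$ such that $N(L_n) = N(L_a)$ for all $n \geq a$.

We claim that the hypotheses also hold over $L_a$, for the group $\Gamma^{p^a}$.
Shapiro's lemma identifies the cohomology groups for $L_a$ with those for $L$.
For $c \in N(L)$, it identifies the pairing over $L_a$ with $\pr \circ B_c$, where $\pr: \Omega \to \F_p[[\Gamma^{p^a}]]$ restricts a measure to $\Gamma^{p^a}$.
This is non-zero for $c \neq 0$, because the kernel of $\pr$ contains no non-zero ideal.
So the kernel of $c \mapsto B_c$ on $N(L_a)$ is a module over the $p$-group $\Gal(L_a/L)$ with no non-zero invariants, by \eqref{eq:descent}.
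It is therefore zero, which proves the claim.
Replacing $L$ by $L_a$ only changes $\varepsilon$, so we may assume $N(L_n) = N(L)$ for all $n$.

Choose finitely many pairs $(v_i, w_i)$ and an integer $s$ such that $c \mapsto (B_c(v_i, w_i) \bmod t^s)_i$ is injective on $N(L)$.
It remains injective on $N(L) \otimes \ol{\F}_p$.
Let $c$ be a non-zero element of this space, and choose $i$ with $\beta = B_c(v_i, w_i) \not\equiv 0 \bmod t^s$.
For $g, g' \in \ol{\F}_p[t]/t^{p^n} = \ol{\F}_p[\Gal(L_n/L)]$, Shapiro's lemma turns $g v_i$ and $g' w_i$ into classes in $H^1(L_n, \ol{\F}_p)$.
The value $b_c(g v_i, g' w_i)$ is the coefficient of the identity element in $g g' \beta$.
Hence $b_c$ has rank at least $p^n - s$ over $L_n$.
Proposition \ref{prop:cone} gives $\codim Y(L_n) \geq p^n - s - 2 \dim N(L)$.
\end{proof}

\section{Facts on Shimura curves}\label{sec:curves}

In \S \S \ref{sec:curves}--\ref{sec:second} and in the appendix, $E$ is an admissible CM-field, $F$ is its real subfield, and $\tau \in G_F$ is a complex conjugation.
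The extension $E/F$ is unramified at the finite primes not above $p$, and such a prime $v$ is inert if and only if $\sN v \equiv -1 \bmod p$.
We identify a non-split prime of $F$ with the prime of $E$ above it, and write $S_p$ for the set of $p$-adic primes.
Put $d = [F:\Q]$.
For $\pe \in S_p$ we have
\begin{equation}\label{eq:deg}
d_{\pe} := [F_{\pe}:\Q_p] \geq (p-1)/2 \geq 2.
\end{equation}
We fix a uniformizer $\varpi_v$ of each $F_v$.

\subsection{The curves}\label{subsec:curves}

If $d$ is odd, put $Q = \emptyset$.
If $d$ is even, put $Q = \{q\}$, where $q \nmid p$ is a fixed inert prime.
Let $\LL$ be the set of inert primes outside $S_p \cup Q$.
Let $D$ be the quaternion algebra over $F$ ramified exactly at $Q$ and at all real places but one.
We embed $E$ in $D$ and consider the $F$-groups
\[
\sS = E^{\times}/F^{\times} \subset G = D^{\times}/F^{\times}.
\]

For finite $v \notin Q$, we identify $D_v$ with $M_2(F_v)$ as follows, compatibly with a global order at almost all $v$.
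If $v$ splits, $E_v$ is the diagonal algebra.
Otherwise $D_v = \End_{F_v}(E_v)$, with a basis $(\theta_v, 1)$ such that $\OO_{E_v} = \OO_{F_v}[\theta_v]$.

Let $\nu = (\nu_{\pe})_{\pe \in S_p}$ be a family of characters with $\nu_{\pe} \in \{1, \eta_{\pe}\}$.
Let $k \geq 1$, and let $\fn$ be an ideal of $F$ all of whose prime factors split in $E$.
Let $K \subset G(\A_f)$ be the image of $\prod_v K_v$, where
\[
K_{\pe} = \{ g \in K_0(\pe^k) \mid \nu_{\pe}(\det g) = 1 \}, \qquad K_q = \OO_{D_q}^{\times},
\]
and $K_v = K_0(\fn)_v$ at the other primes.
Here $K_0$ denotes the matrices that are upper triangular modulo the given ideal.

We always take $k$ and $\fn$ so large that every group $G(F) \cap gKg^{-1}$ is torsion-free.
This is possible for the following reason.
The torsion elements $\gamma \neq 1$ of these groups lie in finitely many conjugacy classes of $G(F)$.
For each of them, choose a prime that does not split in $F(\gamma)$ and is either $p$-adic or split in $E$.
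At that prime $\gamma$ fixes only a bounded part of the tree, so a deep enough level excludes it.

Let $C$ be the Shimura curve over $F$ of level $K$, with
\[
C(\mathbb{C}) = G(F) \backslash \big((\mathbb{C} \setminus \mathbb{R}) \times G(\A_f)/K\big),
\]
and put $J = \Pic^0(C)$.
Hecke operators act covariantly on divisors.
In particular,
\[
U_{\pe}[z, g] = \sum_{a \bmod \pe} [z, g u_a], \qquad u_a = \begin{pmatrix} \varpi_{\pe} & a \\ 0 & 1 \end{pmatrix}.
\]
The operators $U_{\pe}$ and the groups $K_0(\pe^k)/K_{\pe}$ generate a finite commutative $\Z_p$-algebra of endomorphisms of $\Pic(C_{\ol{F}}) \otimes \Z_p$.
Let $e$ be the idempotent that cuts out the part where, residually, $U_{\pe}$ acts as $\nu_{\pe}(\varpi_{\pe})$ and $K_0(\pe^k)$ acts as $\nu_{\pe} \circ \det$, for all $\pe$.
The operator $U_{\pe}$ permutes the geometric components and multiplies degrees by $\sN\pe$.
Hence $e$ maps every divisor into $J(\ol{F}) \otimes \Z_p$.
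We put $T = e T_p J$.

\subsection{Local properties}\label{subsec:local}

We use the following standard facts at a prime $\ell \in \LL$ (see \cite{Car1}, \cite{Nek07}, \cite{Zha}).
The curve $C$ has good reduction at $\ell$, and $T_{\ell} = \Fr_{\ell} + \sN\ell \cdot \Fr_{\ell}^{-1}$ on the geometric points of the special fiber.
The supersingular points are fixed by $\Fr_{\ell}^2$.
Points with complex multiplication by $E$ have supersingular reduction.

\begin{lem}\label{lem:local}
\begin{itemize}
\item[(1)] For $\pe \in S_p$, there is a $G_{F_{\pe}}$-submodule $T_{\pe}^+ \subset T$ such that $T_{\pe}^- = T/T_{\pe}^+$ is torsion-free and unramified over $E_{\pe}$.
All composition factors of $T_{\pe}^-/p$ are $\nu_{\pe}$, and all those of $T_{\pe}^+/p$ are $\nu_{\pe}\eta_{\pe}$.
Over any finite extension of $E_{\pe}$, the Kummer class of a point of $J$ has unramified image in the cohomology of $T_{\pe}^-$.
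\item[(2)] At $q \in Q$, the variety $J$ is uniformized by a torus $\mathcal{T}$ which splits over $E_q$.
Up to a sign, Frobenius acts on the character group of $\mathcal{T}$ as the involution $w_q$ given by a uniformizer of $D_q$.
The Kummer image of $J(E_q)$ in $H^1(E_q, J[p])$ comes from $H^1(E_q, \mathcal{T}[p])$.
\end{itemize}
\end{lem}

\begin{proof}
By \cite{Car2}, $T_pJ \otimes \ol{\Q}_p$ is a direct sum of representations attached to Hilbert cusp forms of weight two and trivial central character, and these satisfy local-global compatibility outside $p$.

(1) Twist a form contributing to $T$ by a quadratic character with components $\nu_{\pe}$.
The result is ordinary, with $U_{\pe}$-eigenvalue congruent to $1$.
By \cite[Theorem 2]{Wil}, its representation has an unramified quotient at $\pe$ on which Frobenius acts by this eigenvalue.
This gives the filtration.
Kummer classes lie in the Bloch--Kato subspace $H^1_f$, which for an unramified representation is the unramified subspace.
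As $T_{\pe}^-$ is torsion-free, the last assertion follows.

(2) All the forms are special at $q$, with sign given by $w_q$.
So $J$ has purely toric reduction, with the stated action of Frobenius.
The period lattice has trivial $G_{E_q}$-action, so $\mathcal{T}(E_q) \to J(E_q)$ is surjective.
\end{proof}

\subsection{Quotients arising from weight one forms}

We view characters of the compact group $\mathcal{C} = \sS(\A)/\sS(F)$ of finite order as anticyclotomic characters of $G_E$.

\begin{defn}
A non-trivial character $\chi$ of $\mathcal{C}$ of $p$-power order is \emph{suitable} if it is trivial on $\sS(F_v)$ for every non-split $v \notin Q$, and non-trivial on $\sS(F_q)$ for $q \in Q$.
\end{defn}

\begin{lem}\label{lem:char}
Let $c$ be an everywhere unramified character of $\mathcal{C}$ with $c^p = 1$.
Then there is a suitable $\chi$ with $\chi^p = c$.
\end{lem}

\begin{proof}
Fix a split prime $v_0$.
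Let $\mathcal{D} \subset \sS(\A)$ be the product of the compact groups $\sS(F_v)$, for all non-split $v$, and of the maximal compact subgroup of $\sS(F_{v_0})$.
Since $\sN v_0 \equiv 1$ and $\sN q \equiv -1 \bmod p$, there is a character $\chi_0$ of $\mathcal{D}$ of order $p$ which is non-trivial exactly at the primes in $\{v_0\} \cup Q$.

Suppose that $x \in \mathcal{D}$ and $y \in \sS(\A)$ satisfy $xy^p = \gamma \in \sS(F)$.
Then $\gamma/\ol{\gamma}$ is a $p$-th power at a set of primes of $E$ of density one, so it is a $p$-th power in $E$.
As $F$ contains no non-trivial $p$-th root of unity, $\gamma$ is a $p$-th power in $\sS(F)$.
After changing $y$ by an element of $\sS(F)$, we have $xy^p = 1$.
Then every component of $y$ lies in a compact subgroup, so $c(y) = 1$ and $\chi_0(x) = 1$.

Thus $xy^p \mapsto \chi_0(x)c(y)$ is a character of a closed subgroup of $\mathcal{C}$.
Any extension of it to $\mathcal{C}$ has the required properties.
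\end{proof}

Let $\chi$ be suitable, and let $\rho = \Ind_{G_E}^{G_F} \chi$, with coefficients in $\Q_p(\chi)$.
By a \emph{reduction} of $\rho$ we mean the reduction of a stable $\Z_p[\chi]$-lattice modulo the maximal ideal.
It is a two-dimensional $\F_p$-representation with composition factors $1$ and $\eta$.
For non-split $v \notin Q$, its restriction to $G_{F_v}$ is $1 \oplus \eta_v$.

\begin{defn}
Let $V$ be a non-zero quotient of a reduction of $\rho$.
A $G_F$-equivariant surjection $\pi: T \to V$ is an \emph{ordinary quotient of type $\nu$} if $\pi \circ U_{\pe} = \nu_{\pe}(\varpi_{\pe}) \pi$ for all $\pe \in S_p$.
We then also write $\pi$ for the map $\pi \circ e$ on $J[p]$, and put
\[
V_{\pe}^+ = \pi(T_{\pe}^+), \qquad V_q^+ = \pi(\mathcal{T}[p]).
\]
\end{defn}

By Lemma \ref{lem:local}(1), $V_{\pe}^+$ is the $\nu_{\pe}\eta_{\pe}$-eigenspace of $G_{F_{\pe}}$ in $V$.

\begin{prop}\label{prop:exist}
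Let $\chi$ be suitable and let $\nu$ be arbitrary.
For some $k$ and $\fn$, there is an ordinary quotient $\pi: T \to V$ of type $\nu$ such that $V$ is a reduction of $\rho$.
\end{prop}

\begin{proof}
\emph{Step 1: a family.}
Choose a character $\psi$ of $G_F$ with $\psi^2 = 1$ and $\psi_{\pe} = \nu_{\pe}$ for all $\pe$.
The representation $\rho \otimes \psi$ comes from a Hilbert cusp form of parallel weight one.
Its restriction at $\pe$ is $1 \oplus \eta_{\pe}$, so the form has a $p$-stabilization with every $U_{\pe}$-eigenvalue equal to $1$.
By \cite[Theorem 3]{Wil}, an ordinary $p$-stabilized newform of weight one is a specialization of a Hida family.
Take such a family, over a local domain $\mathbb{I}$, and twist it by $\psi$.
Let $\boldsymbol{\rho}$ be the Galois representation of the twisted family.
It specializes to $\rho$.

Let $v \nmid p$.
The monodromy operator of $\boldsymbol{\rho}$ at $v$ is zero.
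Otherwise the eigenvalues of a Frobenius element would have ratio $\sN v$, which is impossible for the finite image representation $\rho$.
So inertia at $v$ acts through a finite group, and the inertial type is constant in the family.

Consider the infinitely many classical specializations of weight two.
They are unramified at $\LL$, and their conductors at the split primes divide a fixed ideal, which we take to divide $\fn$.
Their central characters are unramified outside $p$.
These characters have $p$-power order, because $\det \rho = \eta$ is congruent to the cyclotomic character.
At $q$ the forms are supercuspidal of depth zero.
Hence they transfer to $D^{\times}$, and $\OO_{D_q}^{\times}$ acts on the transfers through its residue field, by characters with the same kernel as $\chi_q$.

\emph{Step 2: a tower of curves.}
For $j \geq k$, let $C_{0,j}$ be the curve $C$ with $k$ replaced by $j$.
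Consider the Shimura curve for $D^{\times}$ whose level is obtained from that of $C_{0,j}$ by replacing $K_0(\pe^j)$ with $K_1(\pe^j)$, and $K_q$ with the kernel just mentioned.
It is an abelian \'etale covering of $C_{0,j}$.
Let $C_j$ be the maximal subcovering whose group $A_j$ is a $p$-group.
The group $A = \varprojlim A_j$ is generated by the center and by $\OO_{D_q}^{\times}$.
By Step 1, each weight two specialization occurs in the ordinary cohomology of some $C_j$.

We now use Hida's control argument \cite{Hid}.
The operator $U_{\pe}$ kills $H^0(C_{j, \ol{F}}, \F_p)$, and it lowers the level $K_0(\pe^j)$ when $j \geq 2$.
So the Hochschild--Serre sequence gives
\[
H^1(C_{j, \ol{F}}, \F_p)^{\mathrm{ord}, A_j} = H^1(C_{0, j, \ol{F}}, \F_p)^{\mathrm{ord}} = H^1(C_{\ol{F}}, \F_p)^{\mathrm{ord}}.
\]
For the same reason, the transition maps in $j$ are injective on the ordinary parts of $H^1(-, \F_p)$.
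Put $\mathbf{T} = \varprojlim_j (T_p \Pic^0 C_j)^{\mathrm{ord}}$.
It follows that $\mathbf{T}$ surjects onto each term of the limit and that
\begin{equation}\label{eq:control}
(\mathbf{T}/p)_A \simeq (T_pJ/p)^{\mathrm{ord}}.
\end{equation}
In particular $\mathbf{T}$ is finitely generated over $\Z_p[[A]]$.

\emph{Step 3: specialization to weight one.}
Let $\mathfrak{h} \subset \End(\mathbf{T})$ be the algebra generated, over the Iwasawa algebra of the center, by almost all $T_v$, the $U_{\pe}$, and the operators $\diag(u, 1)$ for units $u$ at $p$.
The module $\mathbf{T}$ is finitely generated and faithful over $\mathfrak{h}$.
The weight two points are Zariski dense in $\mathbb{I}$, so the twisted family defines a homomorphism $\mathfrak{h} \to \mathbb{I}$.
Specializing it to weight one gives $\mathfrak{h} \to \Z_p[\chi]$.
This map sends $U_{\pe}$ to $\nu_{\pe}(\varpi_{\pe})$ and $\diag(u, 1)$ to $\nu_{\pe}(u)$.

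By Nakayama's lemma, $W = \mathbf{T} \otimes_{\mathfrak{h}} \Q_p(\chi)$ is non-zero.
By the Eichler--Shimura relation, every $g \in G_F$ satisfies on $W$ the characteristic polynomial of $\rho'(g)$.
Here $\rho'$ is $\rho$ or, depending on conventions, its twist by a character with trivial reduction.
Since $\rho'$ is absolutely irreducible of dimension two, $W$ is a direct sum of copies of $\rho'$ by \cite{BLR}.
We may choose the decomposition so that $A$ acts by scalars on each copy.

Project onto one copy, and let $V$ be the reduction of the lattice spanned by the image of $\mathbf{T}$.
The pro-$p$ group $A$ acts trivially on $V$.
By \eqref{eq:control}, the surjection $\mathbf{T} \to V$ factors through $(T_pJ/p)^{\mathrm{ord}}$, and by the values of the Hecke operators it factors through $T$.
\end{proof}

\section{Heegner classes modulo $p$}\label{sec:heegner}

We fix an ordinary quotient $\pi: T \to V$.
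From now on $\Gamma = \Gal(E^{\ac}/E) \simeq \Z_p^d$, and $\FF$ is the field of fractions of $\Omega = \F_p[[\Gamma]]$.
Cohomology with coefficients over $\FF$ means the cohomology over $\Omega$, tensored with $\FF$.

\subsection{The construction}

Let $z_0$ be a fixed point of $\sS(F)$ in $\mathbb{C} \setminus \mathbb{R}$.
The letter $\fc$ denotes an ideal $\prod_{\pe} \pe^{n_{\pe}}$ with all $n_{\pe} \geq k$.
For $\ell \in \LL$ we put
\[
g_{\fc} = \prod_{\pe} \diag(\varpi_{\pe}^{n_{\pe}}, 1), \qquad
x_{\fc} = [z_0, g_{\fc}], \qquad
x_{\fc\ell} = [z_0, g_{\fc} \diag(\varpi_{\ell}, 1)].
\]
By Shimura's reciprocity law, these points are defined over the ring class fields $E[\fc]$ and $E[\fc\ell]$.
Since $\sS(F) \cap g_{\fc} K g_{\fc}^{-1}$ is finite and torsion-free, no global units intervene in the relative Galois groups.
Thus $E[\fc\pe]/E[\fc]$ and $E[\fc\pe\ell]/E[\fc\ell]$ have degree $\sN\pe$ and are totally ramified above $\pe$.
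Likewise $E[\fc\ell]/E[\fc]$ is cyclic of degree $\sN\ell + 1$ and totally ramified above $\ell$.
The primes in $\LL \cup Q$ split completely in $E[\fc]/E$, and $q$ splits completely in $E[\fc\ell]/E$.

For $n = n_{\pe}$ one checks that $(1 + a \varpi_{\pe}^n \theta_{\pe}) g_{\fc\pe} \in g_{\fc} u_a K$.
The condition on the determinant holds because $\nu_{\pe}$ is trivial on norms.
This and the analogous computation at $\ell$ give the usual trace relations
\[
\operatorname{Tr} x_{\fc\pe} = U_{\pe} x_{\fc}, \qquad
\operatorname{Tr} x_{\fc\pe\ell} = U_{\pe} x_{\fc\ell}, \qquad
\operatorname{Tr} x_{\fc\ell} = T_{\ell} x_{\fc}
\]
for the three extensions above.
So the points
\[
y_{\fc} = \Big(\prod_{\pe} U_{\pe}^{-n_{\pe}}\Big) e x_{\fc}, \qquad
y_{\fc\ell} = \Big(\prod_{\pe} U_{\pe}^{-n_{\pe}}\Big) e x_{\fc\ell}
\]
are compatible under traces as $\fc$ varies.

Put $\cG = \varprojlim_{\fc} \Gal(E[\fc]/E)$, and let $\Delta$ be its torsion subgroup, so that $\Gamma = \cG/\Delta$.
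Let $\Omega_{\fc}$ be the $\F_p$-group ring of the quotient of $\Gal(E[\fc]/E)$ by the image of $\Delta$.
For $z \in H^1(G_{E[\fc]}, J[p])$, let
\[
[z] \in H^1(G_E, V \otimes \Omega_{\fc}(\Psi))
\]
be the corestriction of $\pi(z) \otimes 1$.
Applying this to the Kummer classes of the $y_{\fc}$ and passing to the limit, we obtain
\[
\kappa \in H^1(G_E, V \otimes \Omega(\Psi)).
\]

Let $\ell \in \LL$.
For a supersingular point $x$ modulo $\ell$, put
\begin{equation}\label{eq:f}
f_{\ell}(x) = \pi\big((\Fr_{\ell}^2 - 1)(ex/p)\big) \in V.
\end{equation}
This does not depend on the choice of $ex/p$, because $\Fr_{\ell}^2$ acts trivially on $V$.
By the formula for corestriction,
\begin{equation}\label{eq:value}
\kappa(\Fr_{\ell}^2) = \pm \sum_{\sigma \in \Gal(E[\fc]/E)} f_{\ell}(\red \sigma x_{\fc}) \otimes \Psi(\sigma)
\quad \text{in } V \otimes \Omega_{\fc}.
\end{equation}

\subsection{Non-vanishing}

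\begin{lem}\label{lem:discs}
Let $f \neq 0$ be a vector in a smooth $\F_p$-representation of $G(F_{\pe})$.
Suppose that $K_0(\pe^k)$ acts on $f$ by $\nu_{\pe} \circ \det$ and that $\sum_a u_a f = \nu_{\pe}(\varpi_{\pe}) f$.
Then, for any finite subgroup $\Delta_{\pe} \subset \sS(F_{\pe})$ and all large $n$,
\[
\sum_{t \in \Delta_{\pe}} t \diag(\varpi_{\pe}^n, 1) f \neq 0.
\]
\end{lem}

\begin{proof}
The character $\nu_{\pe} \circ \det$ is trivial on $\sS(F_{\pe})$.
Twisting by it, we may assume $\nu_{\pe} = 1$.
Since $\sum_a u_a$ lowers the level, $f$ is fixed by $K_0(\pe)$, which is the stabilizer of the disc $\OO = \OO_{F_{\pe}}$ in $\mathbb{P}^1(F_{\pe})$.
Put $f_{g\OO} = gf$.
The relation $\sum_a u_a f = f$ says that this rule is additive under subdivision of discs.
So it extends to an additive and equivariant map $Z \mapsto f_Z$ on the compact open sets $Z \neq \mathbb{P}^1(F_{\pe})$.

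We claim that $f_Z \neq 0$ if $Z \neq \emptyset$.
We may assume $\infty \notin Z$, so that $Z$ is a subset of $\pe^{-r}/\pe^r$ for some $r$.
The induced linear map on $\F_p[\pe^{-r}/\pe^r]$ commutes with translations.
It is non-zero on the constant function, which spans the socle, so it is injective.
This proves the claim.

The group $\sS(F_{\pe})$ acts freely on $\mathbb{P}^1(F_{\pe})$.
For large $n$, the discs $t \pe^n$ with $t \in \Delta_{\pe}$ are therefore disjoint and do not cover $\mathbb{P}^1(F_{\pe})$.
We apply the claim to their union.
\end{proof}

Fix $P \in S_p$.
An element of $G_E^{\mathrm{ab}}$ is called \emph{$P$-rational} if it is represented by an id\`ele whose $P$-component lies in $E^{\times}F_P^{\times}$.
We use the following theorem of Cornut and Vatsal.

\begin{thm}[{\cite[Corollary 2.10 and \S 3]{CV}}]\label{thm:CV}
Let $\ell \in \LL$, and consider a Shimura curve for $G$ whose level is maximal at $\ell$.
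Let $\Sigma$ be the set of its supersingular points modulo $\ell$, and $\Sigma \to \pi_0$ the map to the set of geometric components.
Let $R \subset G_E^{\mathrm{ab}}$ be a finite set whose elements are distinct modulo the $P$-rational elements.
Then, for all but finitely many points $x = [z_0, g]$ with $g \in G(F_P)$, the set
\[
\{ (\red \delta\sigma x)_{\delta \in R} \mid \sigma \in G_E^{\mathrm{ab}} \}
\]
is a union of fibers of $\Sigma^R \to \pi_0^R$.
\end{thm}

\begin{prop}\label{prop:nonzero}
If $\dim V = 1$, then $\kappa$ is not $\Omega$-torsion.
\end{prop}

\begin{proof}
By Proposition \ref{prop:ihara}, there is an $\ell \in \LL$ such that $f = f_{\ell}$ is non-zero.
It suffices to show that $\kappa(\Fr_{\ell}^2) \neq 0$ in the domain $\Omega$.

Let $\Delta_{\pe}$ be the torsion subgroup of $\sS(F_{\pe})$.
The group $\Delta_1 = \prod_{\pe \neq P} \Delta_{\pe}$ embeds in $\Delta$.
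It contains every $\delta \in \Delta$ that is the image of a $P$-rational element.
Indeed, represent $\delta$ by $s \in \sS(\A_f)$ with $s_P = 1$.
A power of $s$ has the form $\gamma u$, with $\gamma \in \sS(F)$ and $u$ a unit id\`ele trivial at $p$.
The component at $P$ shows that $\gamma = 1$.
Hence $s_{\pe}$ is torsion for $\pe \in S_p$, and $s_v$ is a unit for $v \nmid p$.

We regard $f$ as a vector in the space of functions on the supersingular points of all levels prime to $\ell$.
It satisfies the hypotheses of Lemma \ref{lem:discs} at every $\pe$.
Applying the lemma successively at each $\pe \neq P$, we find arbitrarily large integers $n_{\pe}$ such that
\[
f' = \prod_{\pe \neq P} \Big( \sum_{t \in \Delta_{\pe}} t \diag(\varpi_{\pe}^{n_{\pe}}, 1) \Big) f \neq 0.
\]
We fix them so large that $\Delta$ embeds in $\Gal(E[\fc]/E)$ for all large $n_P$.
Let $R \subset G_E^{\mathrm{ab}}$ lift a set of representatives of $\Delta/\Delta_1$, with $1 \in R$.
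Put $x = [z_0, \diag(\varpi_P^{n_P}, 1)]$, on a curve of a fixed level at which $f'$ is defined.
Up to sign, the coefficient of $\Psi(\sigma)$ in \eqref{eq:value} is
\begin{equation}\label{eq:coef}
\sum_{\delta \in R} f'(\red \delta\sigma x).
\end{equation}

A function that factors through $\pi_0$ is killed by $U_P$, whereas $U_P f' = \pm f'$.
So $f'$ is non-constant on some fiber of $\Sigma \to \pi_0$.
The set of such fibers is stable under $\Fr_{\ell}$, because $f' \circ \Fr_{\ell} = \pm f'$.
The group $G_F$ acts transitively on $\pi_0$, and $\ell$ is inert in $E$.
Hence every $G_E$-orbit in $\pi_0$ contains such a fiber.

For large $n_P$, Theorem \ref{thm:CV} now provides two values of $\sigma$ for which the sums \eqref{eq:coef} differ in the term $\delta = 1$ and agree in all other terms.
One of the two sums is non-zero.
\end{proof}

\subsection{A reciprocity law}

Put $V^* = \Hom(V, \mu_p)$ and $M = E^{\ac}(J[p])$.
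Choose $g \in G_{E(J[p])}$ with $u = \Psi(g) \neq 1$.
The image of $g$ in $\Gal(M/E)$ is central and acts on $V \otimes \Omega(\Psi)$ as $u$.
Hence the restriction map
\begin{equation}\label{eq:res}
H^1(G_E, V \otimes \FF(\Psi)) \to \Hom(G_M, V \otimes \FF)
\end{equation}
is injective.
The same holds for $V^*$ and for $\F_p$.

\begin{prop}\label{prop:recip}
Let $s \in H^1(G_E, V^* \otimes \FF(\Psi))$ be unramified at the primes outside $S_p \cup Q$ that do not divide $\fn$.
Suppose that, for each $v \in S_p \cup Q$, the localization of $s$ comes from $H^1(E_v, (V_v^+)^{\perp} \otimes \FF(\Psi))$.
Then
\[
\langle \kappa(\sigma), s(\sigma) \rangle = 0 \qquad \text{for all } \sigma \in G_M.
\]
\end{prop}

\begin{proof}
At a split prime, $\Psi$ sends Frobenius to an element of infinite order, so the local cohomology is torsion.
After scaling $s$, we may therefore assume that it is defined over $\Omega$, that the local conditions hold over $\Omega$, and that $s$ is trivial at the primes dividing $\fn$.
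Write $\sigma^{\tau} = \tau\sigma\tau$, and put $s'(\sigma) = \tau s(\sigma^{\tau})$, where $\tau$ acts on $V^*$ only.
Then $s'$ is a class with coefficients in $V^* \otimes \Omega(\Psi^{-1})$ with the same local properties.

\emph{Step 1: derivative classes.}
Let $\ell \in \LL$ be such that $\Fr_{\ell}$ acts on $J[p]$ as $\tau$.
Then $T_{\ell}$ kills $J[p]$, so $T_{\ell}/p$ is an endomorphism of $J$.
Let $\gamma$ generate $\Gal(E[\fc\ell]/E[\fc])$, compatibly in $\fc$, and put
\[
y' = \sum_{i=1}^{\sN\ell} i \gamma^i y_{\fc\ell}, \qquad
y'' = \frac{\sN\ell + 1}{p} y_{\fc\ell} - \frac{T_{\ell}}{p} y_{\fc}.
\]
Then $(\gamma - 1) y' = p y''$, and $y''$ has trace zero to $E[\fc]$.
Let $\xi$ be the cocycle of $\langle \gamma \rangle$ with $\xi(\gamma) = y''$.
As in \cite{McC2}, the formula
\[
z_{\fc}(\sigma) = (\sigma - 1)(y'/p) - \xi(\sigma)
\]
defines a class $z_{\fc} \in H^1(G_{E[\fc]}, J[p])$, whose restriction to $E[\fc\ell]$ is the Kummer class of $y'$.
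This construction is functorial in the abelian variety.
Applying it to the trace map from the Weil restriction of $J$, we see that $z_{\fc}$ is the corestriction of $z_{\fc\pe}$.
We put $\kappa_{\ell} = [z_{\fc}]$.

\emph{Step 2: the local pairings of $\kappa_{\ell}$ and $s'$ vanish away from $\ell$.}
At the primes dividing $\fn$, the class $s'$ is trivial.
At the other primes outside $S_p \cup Q \cup \{\ell\}$, both classes are unramified.
Above $q$, the class $z_{\fc}$ is a Kummer class, since $q$ splits completely in $E[\fc\ell]$.
By Lemma \ref{lem:local}(2), $\kappa_{\ell}$ then comes from $V_q^+$.

Let $w$ be a place above $\pe$.
Put $L_0 = E[\fc]_w$ and $L_1 = E[\fc\pe]_w$, and let $L_2$ be the maximal unramified extension of $E[\fc\ell]_w$.
The fields $L_1$ and $L_2$ are linearly disjoint over $L_0$.
By Lemma \ref{lem:local}(1), the image of $z_{\fc\pe}$ in $\Hom(G_{L_1}, V/V_{\pe}^+)$ vanishes on $G_{L_1L_2}$.
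It is therefore the restriction of a homomorphism on $G_{L_0}$.
Its corestriction is zero, since $[L_1:L_0] = \sN\pe$.
So $\kappa_{\ell}$ has zero image in the local cohomology of $V/V_{\pe}^+$, as required.

\emph{Step 3: the pairing at $\ell$.}
Denote reduction above $\ell$ by a bar, and write $\ol{y}_{\fc} = p b$.
All points of $T_{\ell} x_{\fc}$ reduce to $\Fr_{\ell}\, \ol{x}_{\fc}$, so $\ol{y}_{\fc\ell} = \Fr_{\ell}\, \ol{y}_{\fc}$.
Lift $\gamma$ to the inertia group.
Since reduction is injective on $J[p]$, we get
\[
z_{\fc}(\gamma) = - \ol{y''} = -\big((\sN\ell + 1)\Fr_{\ell} - T_{\ell}\big) b
= -\sN\ell \cdot \Fr_{\ell}^{-1} (\Fr_{\ell}^2 - 1) b = \tau (\Fr_{\ell}^2 - 1) b.
\]
The same computation applies to all conjugates of the points.
Hence $\kappa_{\ell}(\gamma) = \tau \kappa(\Fr_{\ell}^2)$.
As $s'$ is unramified at $\ell$, Step 2 and global reciprocity give
\begin{equation}\label{eq:recip}
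\langle \tau \kappa(\Fr_{\ell}^2), s'(\Fr_{\ell}^2) \rangle = 0 \quad \text{in } \Omega_{\fc}.
\end{equation}

\emph{Step 4: varying $\ell$.}
Let $\sigma \in G_M$.
For each $\fc$, Chebotarev's theorem lets us take $\Fr_{\ell}$ as close to $\tau\sigma$ as we wish.
Since $(\tau\sigma)^2 = \sigma^{\tau}\sigma$, we deduce from \eqref{eq:recip} that
\[
\langle \tau\kappa(\sigma) + \tau\kappa(\sigma^{\tau}), \ s'(\sigma) + s'(\sigma^{\tau}) \rangle = 0 \quad \text{in } \Omega.
\]
Replace $\sigma$ by $g^i \sigma g^{-i}$.
This multiplies $\kappa(\sigma)$ and $s'(\sigma^{\tau})$ by $u^i$, and the other two terms by $u^{-i}$.
As $u$ has infinite order, the coefficient of $u^{2i}$ must vanish.
That coefficient is $\langle \tau\kappa(\sigma), \tau s(\sigma) \rangle = - \langle \kappa(\sigma), s(\sigma) \rangle$.
\end{proof}

\section{The second main theorem}\label{sec:second}

\subsection{Bounds for Selmer groups}

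For $I \subset S_p$, let $\Sel_I \subset H^1(E, \FF(\Psi))$ be the subspace of classes that are trivial at every $\pe \in S_p \setminus I$.
The character $\Psi$ is non-trivial at each $\pe$.
So the local $H^0$ and $H^2$ vanish over $\FF$, and the Euler characteristic formulas give
\begin{equation}\label{eq:euler}
\dim H^1(E_{\pe}, \FF(\Psi)) = 2 d_{\pe}, \qquad \dim H^1(E, \FF(\Psi)) \geq d.
\end{equation}
Conjugation by $\tau$ gives $\FF$-linear isomorphisms between the cohomology groups of $\Psi$ and of $\Psi^{-1}$.
Since $E$ is admissible, it does so separately at each $\pe$.

\begin{lem}\label{lem:rankone}
Let $\pi: T \to V$ be an ordinary quotient of type $\nu$, where $V$ is the character $\xi \in \{1, \eta\}$.
Put $I = \{ \pe \mid \nu_{\pe} = \xi_{\pe} \}$.
Then $\dim \Sel_I \leq 1$.
If $Q = \emptyset$ or $V_q^+ = 0$, then $\Sel_I = 0$.
\end{lem}

\begin{proof}
We have $V_{\pe}^+ = 0$ for $\pe \in I$.
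Let $s \in \Sel_I$, and suppose that $s$ is trivial at $q$ if $V_q^+ \neq 0$.
By Proposition \ref{prop:recip}, $G_M$ is the union of the kernels of $\kappa$ and $s$.
The first kernel is a proper subgroup, by Proposition \ref{prop:nonzero} and \eqref{eq:res}.
Hence $s = 0$.
Finally, triviality at $q$ is at most one linear condition, because the classes in $\Sel_I$ are unramified at $q$.
\end{proof}

\begin{prop}\label{prop:partition}
For every $I \subset S_p$, one of the spaces $\Sel_I$ and $\Sel_{S_p \setminus I}$ has dimension at most one.
\end{prop}

\begin{proof}
Take $\nu_{\pe} = 1$ for $\pe \in I$ and $\nu_{\pe} = \eta_{\pe}$ otherwise.
Apply Proposition \ref{prop:exist} to a character given by Lemma \ref{lem:char}, and then apply Lemma \ref{lem:rankone} to a one-dimensional quotient of $V$.
\end{proof}

\begin{prop}\label{prop:nonsplit}
In Proposition \ref{prop:exist}, suppose that $\nu_{\pe} = \eta_{\pe}$ for all $\pe$.
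Then $V$ is a non-split extension
\begin{equation}\label{eq:ext}
0 \to \F_p(\eta) \to V \to \F_p \to 0,
\end{equation}
and each $V_{\pe}^+$ is a line complementary to $\F_p(\eta)$.
Over $E$, the extension class cuts out the extension of degree $p$ inside the field cut out by $\chi$.
\end{prop}

\begin{proof}
If $\eta$ were a quotient of $V$, Lemma \ref{lem:rankone} would give $\dim \Sel_{S_p} \leq 1$.
This contradicts \eqref{eq:euler} and \eqref{eq:deg}, so we have \eqref{eq:ext}.
The line $V_{\pe}^+$ is the one fixed by $G_{F_{\pe}}$.
The extension remains non-split over $E$, and $G_E$ acts through the cyclic group $\chi(G_E)$.
This gives the last assertion.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:2}(1)]
By duality and conjugation by $\tau$, it suffices to show $\Sel_{\emptyset} = 0$.
By Lemma \ref{lem:char}, there is a suitable $\chi$ of order $p$.
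Let $\pi: T \to V$ be as in Proposition \ref{prop:nonsplit}.
If $Q = \emptyset$, we apply Lemma \ref{lem:rankone} to the quotient $\F_p$ of $V$.

Suppose $Q = \{q\}$.
One of the two maps $\pi \circ (1 \pm w_q)$ is surjective onto $\F_p$, hence onto $V$ because \eqref{eq:ext} is non-split.
We replace $\pi$ by this map.
By Lemma \ref{lem:local}(2), a Frobenius element at $q$ then acts on $V_q^+$ as a scalar.
Its eigenvalues on $V$ are $1$ and $-1$, so $V_q^+ \neq V$.

On the other hand, inertia at $q$ acts trivially on $J[p]/\mathcal{T}[p]$, hence on $V/V_q^+$.
It acts non-trivially on $V$, since $\chi$ has order $p$ and is ramified at $q$.
Therefore $V_q^+ = \F_p(\eta)$, which maps to zero in $\F_p$.
Lemma \ref{lem:rankone} again gives $\Sel_{\emptyset} = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}(2)]
By \eqref{eq:N}, $c$ is represented by a non-constant vector $(a_{\pe})_{\pe \in S_p}$.
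In terms of the local Tate pairings,
\[
B_c(v, w) = \pm \sum_{\pe} a_{\pe} \langle v, w \rangle_{\pe}.
\]
Let $\UU^{\pm}$ be the image of $H^1(E, \FF(\Psi^{\pm 1}))$ in $\bigoplus_{\pe} H^1(E_{\pe}, \FF(\Psi^{\pm 1}))$.
By Poitou--Tate duality, $\UU^+$ and $\UU^-$ are exact annihilators of each other.

Suppose $B_c = 0$.
Then $\UU^+$ is stable under multiplication by $(a_{\pe})$, hence under the projections onto the eigenspaces of this operator.
So there is a partition $S_p = I \sqcup I'$ into non-empty sets such that $\UU^+ = \UU^+_I \oplus \UU^+_{I'}$, where the subscript denotes the vectors supported on the given set.
It follows that $\UU^-_I$ is the exact annihilator of $\UU^+_I$ in the sum over $I$.
These two spaces have the same dimension, by conjugation by $\tau$.
Thus \eqref{eq:euler} and \eqref{eq:deg} give
\[
\dim \Sel_I \geq \dim \UU^+_I = \sum_{\pe \in I} d_{\pe} \geq 2.
\]
The same holds for $I'$, which contradicts Proposition \ref{prop:partition}.
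\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}(3)]
Since $E$ is admissible, $\tau$ fixes the local classes.
So the minus part of $N(E)$ injects into $H^1(E, \F_p)$, and $c$ defines an unramified character of $\mathcal{C}$ of order $p$.
If $d = 2$, then $E = \Q(\mu_5)$, which has no such character.
Hence $d \geq 3$.

By Lemma \ref{lem:char}, choose a suitable $\chi$ with $\chi^p = c$.
Let $V$ be as in Proposition \ref{prop:nonsplit}.
It is unramified outside $p$.
The extension \eqref{eq:ext}, together with the local splittings $V_{\pe}^+$, defines an element of the minus part of $N(E)$.
Its image in $H^1(E, \F_p)$ is a non-zero multiple of that of $c$.
So we may assume that this element is $c$.

Let $\mathcal{S} \subset H^1(E, V \otimes \FF(\Psi))$ be the space of classes whose localization at each $\pe$ comes from $V_{\pe}^+$.
These local conditions induce the strict condition on the submodule in \eqref{eq:ext}, and no condition on the quotient.
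The corresponding triangle of Selmer complexes gives an exact sequence
\[
\mathcal{S} \to H^1(E, \FF(\Psi)) \xrightarrow{\pm c \, \cup} H^2_c(E, \FF(\Psi)).
\]

Suppose $B_c = 0$.
By duality the second map is zero, so the first is surjective.
Triviality at $q$ imposes at most two conditions on $\mathcal{S}$.
The classes in $\mathcal{S}$ that are trivial at $Q$ therefore have an image of dimension at least $d - 2 \# Q \geq 2$.
The image of $\kappa$ in $H^1(G_E, \FF(\Psi))$ is non-zero by Proposition \ref{prop:nonzero}.
So we can choose $s \in \mathcal{S}$, trivial at $Q$, such that $\kappa$ and $s$ have linearly independent images in $H^1(G_E, \FF(\Psi))$.

Let $W \subset (V \otimes \FF)^2$ be the $\FF$-span of the pairs $(\kappa(\sigma), s(\sigma))$ with $\sigma \in G_M$.
By \eqref{eq:res}, $W$ surjects onto the quotient $\FF^2$.
It is stable under $G_E$, and hence under the nilpotent endomorphism of $V$ that maps the quotient in \eqref{eq:ext} onto the submodule.
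Therefore $W = (V \otimes \FF)^2$.

The isomorphism $\bigwedge^2 V \simeq \F_p(\eta) \simeq \mu_p$ identifies $V^*$ with $V$ and $(V_{\pe}^+)^{\perp}$ with $V_{\pe}^+$.
Proposition \ref{prop:recip} gives $\kappa(\sigma) \wedge s(\sigma) = 0$ for all $\sigma \in G_M$.
Since $\kappa$ and $s$ are additive on $G_M$, the quadratic form $(x, y) \mapsto x \wedge y$ vanishes on all of $W$.
This is a contradiction.
\end{proof}

\section{The first main theorem}\label{sec:first}

\begin{thm}\label{thm:main}
Let $E$ be an admissible CM-field, let $F'$ be the Hilbert $p$-class field of its real subfield $F$, and put $E' = EF'$.
There are an anticyclotomic $\Z_p$-extension $\bigcup_n E'_n$ of $E'$ and a constant $\varepsilon > 0$ with the following property.
For all large $n$, and for every finite extension $L$ of $E'_n$ contained in $E^{(p)}$, we have
\[
\codim X(\wt{L}) \geq \varepsilon p^n.
\]
\end{thm}

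\begin{proof}
The extension $F'/F$ is Galois of odd degree, so $E'$ is an admissible CM-field.
We apply Theorem \ref{thm:2} to $E'$.
Put
\[
N_0 = \{ c \in N(E') \mid B_c = 0 \}.
\]
Since $(E')^{\ac}$ is Galois over $F$, the subspace $N_0$ is stable under $\Gal(E'/F)$.
By Theorem \ref{thm:2}(3), complex conjugation acts trivially on it.

Suppose $N_0 \neq 0$.
Then it contains an element $c' \neq 0$ fixed by the $p$-group $\Gal(E'/E)$.
By \eqref{eq:descent}, $c'$ is the restriction of an element $c \in N(E)$ fixed by complex conjugation.
The image of $c$ in $H^1(E, \F_p)$ thus comes from an unramified character of $G_F$, and it becomes trivial over $E'$.
So $c'$ is local, which contradicts Theorem \ref{thm:2}(2).

Hence $N_0 = 0$.
Together with Theorem \ref{thm:2}(1), this verifies the hypotheses of Proposition \ref{prop:criterion} for $(E')^{\ac}/E'$.
We obtain $\codim Y(E'_n) \geq \varepsilon p^n$ for large $n$, and we may assume $\varepsilon \leq 1$.
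Since $\rank_{\Z_p} \Gamma_{E'_n} \geq p^n$ and $(E'_n)^{(p)} = E^{(p)}$, Proposition \ref{prop:ascent} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We have $E' \subset H$ and $HE'_n \subset \wt{H} \subset E^{(p)}$.
So we may take $L_m = HE'_n$ with $n$ large.
If $p$ does not divide the class number of $F$, then $E' = E$, and for the last assertion we take $L_m = E'_n \subset \wt{E}$.
\end{proof}

\begin{cor}
Let $L$ be the maximal $p$-extension of $E'$ in its ray class field modulo $p^j$.
Then $\codim X(\wt{L})$ tends to infinity with $j$.
In particular, Greenberg's generalized conjecture holds for $L$ when $j$ is large.
\end{cor}

\begin{proof}
These fields lie in $E^{(p)}$ and eventually contain any given $E'_n$.
\end{proof}

\appendix

\section{Ordinary classes and supersingular points}\label{sec:app}

The usual forms of Ihara's lemma exclude Eisenstein classes.
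We show here that ordinarity can replace that hypothesis, if we are free to choose the prime.
We keep the notation of \S \S \ref{sec:curves}--\ref{sec:heegner}.

Let $G^1$ be the group of elements of $D$ of reduced norm one.
We use two results.
The first is due to Prasad and Rapinchuk \cite{PR}.
It says that $G^1$ has trivial $S$-congruence kernel if $S$ contains the infinite places and almost all primes in a Chebotarev class, and contains no finite prime at which $D$ ramifies.
(Their hypothesis, the Margulis--Platonov property, is a theorem of Margulis for $G^1$.)
This applies to the union of $\LL$ and the infinite places.
The second is due to Moore \cite{Moo}.
It says that every topological central extension of $\mathrm{SL}_2(F_{\ell})$ by $\F_p$ splits if $\mu_p \not\subset F_{\ell}$, as is the case for $\ell \in \LL$.

\begin{prop}\label{prop:ihara}
Let $\pi: T \to V$ be an ordinary quotient with $\dim V = 1$.
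Then the function $f_{\ell}$ of \eqref{eq:f} is non-zero for some $\ell \in \LL$.
\end{prop}

\begin{proof}
We view $\pi$ as a non-zero class $\alpha \in H^1(C_{\ol{F}}, \F_p)$.
The group $G_F$ acts on it by $1$ or $\eta$, and $U_{\pe}\alpha = \pm\alpha$.
Suppose that $f_{\ell} = 0$ for all $\ell \in \LL$.

\emph{Step 1: the image of $\alpha$ in the direct limit over all levels is fixed by $\mathrm{SL}_2(F_{\ell})$ for each $\ell \in \LL$.}
This is Ihara's argument \cite{Iha}.
Let $\mathcal{Y}$ be the $\F_p$-torsor with class $\alpha$ on the geometric special fiber of $C$ at $\ell$.
Choose an isomorphism $\varphi: (\Fr_{\ell}^2)^* \mathcal{Y} \to \mathcal{Y}$.
At a supersingular point $x$, it is translation by some $\varphi_x \in \F_p$.
On the component of a supersingular point $x'$, the torsor $\mathcal{Y}$ is obtained from $p: J \to J$ by pushing out along $\pi$ and pulling back along $x \mapsto x - x'$.
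Hence, for $x$ on the same component,
\[
\varphi_x - \varphi_{x'} = \pm (f_{\ell}(x) - f_{\ell}(x')) = 0.
\]
We may thus choose $\varphi$ so that $\varphi_x = 0$ for all supersingular $x$.

Consider the curve with additional level $K_0(\ell)$ and its two projections $\pi_1, \pi_2$ to $C$.
Its special fiber consists of two copies of that of $C$, glued at the supersingular points.
On these copies, $(\pi_1, \pi_2)$ is $(\mathrm{id}, \Fr_{\ell})$ and $(\Fr_{\ell}, \mathrm{id})$ respectively \cite{Car1}.
The identity on the first copy and $\varphi$ on the second agree at the double points.
They glue to an isomorphism $\pi_1^* \Fr_{\ell}^* \mathcal{Y} \simeq \pi_2^* \mathcal{Y}$.
So $\pi_2^*\alpha = \pm\pi_1^*\alpha$, also on the generic fiber.

In the direct limit, $\alpha$ is therefore fixed by $K_{\ell}$ and is an eigenvector of $\diag(\varpi_{\ell}, 1)$.
These generate $G(F_{\ell})$, and Step 1 follows.

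\emph{Step 2: $\alpha$ is a congruence class.}
Consider the component of $C(\mathbb{C})$ given by $g \in G(\A_f)$.
Let $K^1 = \prod_v K^1_v$ be the preimage of $gKg^{-1}$ in $G^1(\A_f)$.
The image of $\Lambda = G^1(F) \cap K^1$ in the fundamental group of the component has index a power of $2$.
So, on this component, $\alpha$ is determined by a homomorphism $a: \Lambda \to \F_p$.
We show that $a$ vanishes on a congruence subgroup.

Suppose that it does not.
Let $\mathcal{K} \subset G^1(\A_f)$ be the group generated by $K^1$ and the $\mathrm{SL}_2(F_{\ell})$ with $\ell \in \LL$.
By strong approximation, $\Lambda_{\LL} = G^1(F) \cap \mathcal{K}$ is dense in $\mathcal{K}$.
By Step 1, $a$ agrees on a congruence subgroup with its conjugate by any given element of $\Lambda_{\LL}$.
Hence the intersections of $\ker a$ with the congruence subgroups of $\Lambda$ define a group topology on $\Lambda_{\LL}$.
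The completion $\wt{\mathcal{K}}$ is a central extension of $\mathcal{K}$ by $\F_p$.
The closure of $\Lambda$ in it is the open subgroup $K^1 \times \F_p$, in which $\Lambda$ sits as the graph of $a$.

By Moore's theorem, the extension splits over each $\mathrm{SL}_2(F_{\ell})$.
The splitting maps $K^1_{\ell}$ into $K^1 \times \{0\}$, because $K^1_{\ell} \simeq \mathrm{SL}_2(\OO_{F_{\ell}})$ has no quotient of order $p$.
Since $\mathrm{SL}_2(F_{\ell})$ is perfect, its lift commutes with the preimage of the other factors.
So the projection $K^1 \times \F_p \to \F_p$ extends to $\wt{\mathcal{K}}$, and $a$ extends to $\Lambda_{\LL}$.
By the theorem of Prasad and Rapinchuk, this extension vanishes on a congruence subgroup.
This contradiction proves Step 2.

\emph{Step 3: $U_{\pe}\alpha = 0$.}
By Step 2, on each component $\alpha$ comes from a continuous homomorphism $K^1 \to \F_p$.
Up to conjugation, the factor of $K^1$ at $\pe$ is $K_0(\pe^k) \cap \mathrm{SL}_2(F_{\pe})$.
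Since $p \geq 5$, its upper and lower unipotent elements are commutators with diagonal matrices.
So, at $\pe$, the homomorphism depends only on the upper left entry modulo $\pe^k$.
This entry is unchanged under conjugation by $\diag(\varpi_{\pe}, 1)$.

It follows that, on each component, $U_{\pe}\alpha$ is the transfer, from a subgroup of index $\sN\pe$ in $\Lambda$, of a homomorphism that extends to $\Lambda$.
Such a transfer is zero.
This contradicts $U_{\pe}\alpha = \pm\alpha \neq 0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} J.~Assim and Z.~Boughadi, \emph{On Greenberg's generalized conjecture}, arXiv:2007.10936.

\bibitem{BCG} F.~M.~Bleher, T.~Chinburg, R.~Greenberg, M.~Kakde, G.~Pappas, R.~Sharifi, and M.~J.~Taylor, \emph{Higher Chern classes in Iwasawa theory}, Amer. J. Math. 142 (2020).

\bibitem{BCGb} F.~M.~Bleher, T.~Chinburg, R.~Greenberg, M.~Kakde, R.~Sharifi, and M.~J.~Taylor, \emph{Exterior powers in Iwasawa theory}, J. Eur. Math. Soc. 24 (2022).

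\bibitem{BLR} N.~Boston, H.~W.~Lenstra, and K.~A.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).

\bibitem{Car1} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

\bibitem{Car2} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{Cor} C.~Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. 148 (2002).

\bibitem{CV} C.~Cornut and V.~Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005), 263--309.

\bibitem{Fuj} S.~Fujii, \emph{On Greenberg's generalized conjecture for CM-fields}, J. Reine Angew. Math. 731 (2017).

\bibitem{GL} M.~Green and R.~Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. 90 (1987).

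\bibitem{Gre} R.~Greenberg, \emph{Iwasawa theory---past and present}, Adv. Stud. Pure Math. 30 (2001).

\bibitem{Hid} H.~Hida, \emph{On $p$-adic Hecke algebras for $\mathrm{GL}_2$ over totally real fields}, Ann. of Math. 128 (1988).

\bibitem{How} B.~Howard, \emph{Variation of Heegner points in Hida families}, Invent. Math. 167 (2007).

\bibitem{Iha} Y.~Ihara, \emph{Congruence relations and fundamental groups}, J. Algebra 75 (1982).

\bibitem{Kat} T.~Kataoka, \emph{Higher codimension behavior in equivariant Iwasawa theory for CM-fields}, arXiv:2103.13707.

\bibitem{Kol} V.~A.~Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem{McC2} W.~G.~McCallum, \emph{Kolyvagin's work on Shafarevich--Tate groups}, $L$-functions and Arithmetic, Cambridge Univ. Press, 1991.

\bibitem{McC} W.~G.~McCallum, \emph{Greenberg's conjecture and units in multiple $\Z_p$-extensions}, Amer. J. Math. 123 (2001).

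\bibitem{MS} W.~G.~McCallum and R.~T.~Sharifi, \emph{A cup product in the Galois cohomology of number fields}, Duke Math. J. 120 (2003).

\bibitem{Min} J.~Minardi, \emph{Iwasawa modules for $\Z_p^d$-extensions of algebraic number fields}, thesis, University of Washington, 1986.

\bibitem{Moo} C.~C.~Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).

\bibitem{Nek06} J.~Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem{Nek07} J.~Nekov\'a\v{r}, \emph{The Euler system method for CM points on Shimura curves}, $L$-functions and Galois Representations, Cambridge Univ. Press, 2007.

\bibitem{NQD} T.~Nguyen Quang Do, \emph{On Greenberg's generalized conjecture for families of number fields}, arXiv:2505.07529.

\bibitem{PR} G.~Prasad and A.~S.~Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. 292 (2016); arXiv:1503.03713.

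\bibitem{Sha} R.~T.~Sharifi, \emph{On Galois groups of unramified pro-$p$ extensions}, Math. Ann. 342 (2008).

\bibitem{Vat} V.~Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. 148 (2002).

\bibitem{Wil} A.~Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. 94 (1988).

\bibitem{Yan} T.~Yanagisawa, \emph{On pseudo-null Iwasawa modules, restricted ramification, and Non-freeness Conjecture over CM-fields}, arXiv:2611.34038.

\bibitem{Zha} S.~Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. 153 (2001).

\end{thebibliography}

\end{document}
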